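\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rsc}{\rho_{\rm sc}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\OO}{O}
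\DeclareMathOperator{\oo}{o}

\title{The maximum of the characteristic polynomial\\ of a Wigner matrix, one row at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bourgade, Lopatto and Zeitouni proved that the real and imaginary parts of the centered log-characteristic polynomial of a Wigner matrix have maximum $(\sqrt{2/\beta}+\oo(1))\log N$ in the bulk. We give a short, self-contained proof, which needs only bounded moments of the entries. Optimal bulk rigidity follows.

The matrix is revealed one row at a time while the spectral parameter moves along a straight line, and this makes the log-determinant nearly a martingale. No local law is assumed, and neither the Gaussian ensembles nor Dyson Brownian motion is used.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Extremes of characteristic polynomials}
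The logarithm of the characteristic polynomial of a random matrix receives comparable fluctuations from every scale between $1/N$ and $1$. For unitary matrices, Fyodorov, Hiary and Keating \cite{FHK} predicted that its maximum therefore behaves like that of a branching random walk. Fyodorov and Simm \cite{FS} made the corresponding prediction for the GUE.

Bourgade, Lopatto and Zeitouni \cite{BLZ} established the leading order of this prediction for all Wigner matrices. They first solve the problem for the Gaussian ensembles and then transport the answer to general entries. The purpose of this note is to obtain it directly from the independence of the entries.

\subsection{Results}

\begin{definition}\label{def:wig}
A Wigner matrix is an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H$ whose entries $(H_{ij})_{i\le j}$ are independent and centered. For $i\ne j$ we require $\E|H_{ij}|^2=1/N$, and also $\E H_{ij}^2=0$ if $\beta=2$. Finally, for every $p$ there is a constant $\mu_p$ such that $\E|\sqrt N H_{ij}|^p\le\mu_p$ for all $i,j,N$.
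\end{definition}

This class contains that of \cite[Definition 1.1]{BLZ}, where the tails are stretched exponential. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$ and $\rsc(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. For $\im z\ge0$ set
\[
L_N(z)=\sum_{i=1}^N\log(z-\lambda_i)-N\int\log(z-x)\rsc(x)\,dx .
\]
Logarithms are principal, and $\log(E-\lambda)=\log|E-\lambda|+\ii\pi\one_{\lambda>E}$ for real $E$. The following is the main theorem of \cite{BLZ}, Theorem 1.2 there, for our larger class.

\begin{theorem}\label{thm:main}
Let $H$ be a Wigner matrix. For all $\kappa\in(0,2)$ and $\e>0$, with probability $1-\oo(1)$ both
\[
\sup_{|E|<2-\kappa}\frac{\re L_N(E)}{\sqrt{2/\beta}\,\log N}
\qquad\text{and}\qquad
\sup_{|E|<2-\kappa}\frac{\im L_N(E)}{\sqrt{2/\beta}\,\log N}
\]
lie in $[1-\e,1+\e]$. The same holds for $-\im L_N$.
\end{theorem}

We also recover the two forms of optimal rigidity asked for in \cite[Problem 2]{BLZ} and proved there. Define $\gamma_i$ by $\int_{-2}^{\gamma_i}\rsc=(i-\frac12)/N$.

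\begin{corollary}\label{cor:rig}
Let $H$ be a Wigner matrix and $\kappa\in(0,1/2)$. Maxima are over $\kappa N\le i\le(1-\kappa)N$.
\begin{enumerate}
\item[(i)] $\max_i\pi\rsc(\gamma_i)N(\lambda_i-\gamma_i)/\log N$ converges to $\sqrt{2/\beta}$ in probability.
\item[(ii)] For every $D>0$ there is $C$ such that $\P\big(\max_i|\lambda_i-\gamma_i|>C(\log N)/N\big)\le N^{-D}$ for large $N$.
\end{enumerate}
\end{corollary}

\subsection{Related Works}
For the circular ensembles, the maximum was studied with increasing precision in \cite{ABB,CMN,PZ}. For the GUE, the leading order is due to \cite{LP} (real part) and \cite{CFLW} (imaginary part). Augeri and Zeitouni \cite{AZ} go beyond the leading order for random Jacobi matrices.

For Wigner matrices, the only proof we know is that of \cite{BLZ}. It has three stages. The Gaussian ensembles are treated by loop equations, the local law of \cite{BMP}, and convergence to multiplicative chaos. Matrices with a small Gaussian component are reached by a coupling of Dyson Brownian motions. This requires the homogenization theory of \cite{Bou}, overcrowding estimates, and high-order cumulant expansions. A four-moment comparison then removes the Gaussian component. The last two stages rest on the local law of \cite{EYY}. We use none of these results. Our inputs are a moment bound for quadratic forms and the Gaussian concentration inequality.

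Several ideas below are borrowed. Following a resolvent along the characteristics of a matrix diffusion is a standard method \cite{HL,SW,Bou}. The closest work in spirit is that of Cipolloni and Landon \cite{CL} on i.i.d.\ matrices. They exhibit a branching random walk in the log-determinant along such characteristics, and conclude by moment matching. We replace the diffusion by the sequence of principal minors, whose limiting Stieltjes transform also solves a Burgers-type equation \cite{ST}. Row-by-row martingales for determinants go back to Girko, see \cite{NV}. Martingales in the minor process were used at the spectral edge in \cite{BCEHK,BX}.

Lindeberg's method for a smoothed maximum comes from \cite{Cha,CCK}, and from \cite{BO} for martingales. Lemma \ref{lem:gauss} is a standard fact on Gaussian fields (see \cite{DRZ} for much more), which we reprove by Kistler's method \cite{Kis}. The deterministic passages to and from the real axis, in Sections \ref{sec:axis} and \ref{sec:lower}, are adapted from \cite[Section 3]{BLZ}. What appears to be new is the use of characteristics for the minors at local scales in the bulk, together with the induction of Section \ref{sec:local}.

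\subsection{Proof Ideas}
Let $H_k$ be the upper left $k\times k$ corner of $H$. Write $z=w+1/w$ and evaluate the log-determinant of $H_k$ at $z_k=w+k/(Nw)$. After centering, this gives a process $\Lambda_k$ that goes from $0$ to $L_N(z)$. The point $z_k$ is at height of order $n_k/N$, where $n_k=N|w|^2-k$. Schur's formula gives
\[
\Lambda_{k+1}-\Lambda_k\approx\log\Big(1-\frac{Q_k+\delta_k}{w}\Big)+\frac{\delta_k}{w}.
\]
Here $Q_k$ is a centered quadratic form in the new row, of size $n_k^{-1/2}$, and $\delta_k$ is the error in the semicircle law for $H_k$ at $z_k$. The last term comes from the motion of $z_k$, and it cancels $\delta_k$ to first order. We use this formula twice.

First, it bounds the increments of $\Lambda$ in terms of $\sum_k|\delta_k|^2$. Conversely $\delta_k$ is essentially $\partial_w\Lambda_k/N$, so a finite difference formula bounds it in terms of those increments. An induction on $k$ closes this loop down to height $\e(\log N)/N$, from where the real axis is reached at cost $\OO(\e\log N)$. The same induction shows that the last $N^b$ rows add little to the maximum when $b$ is small.

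Second, for the other rows the third moments of the increments are of order $n_k^{-3/2}$, which is summable. Their conditional covariances follow from the resolvent identity. Lindeberg's method then replaces the increments by Gaussian ones, at all $w$ at once, and yields both bounds on the maximum.

\subsection{Further Comments}
The proof of Corollary \ref{cor:rig}(ii) uses only four moments; see Remark \ref{rem:four}. The paper \cite{BLZ} contains other results, which we do not reprove: the analogue of Theorem \ref{thm:main} for $\beta$-ensembles, universality up to tightness for Gaussian-divisible matrices, and a Gaussian tail bound for individual eigenvalues.

\subsection{Organization}
Section \ref{sec:prelim} derives the formula for one row. Sections \ref{sec:local} and \ref{sec:meso} contain its two applications. Section \ref{sec:final} proves Theorem \ref{thm:main} and Corollary \ref{cor:rig}.

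\section{Preliminary Results}\label{sec:prelim}

Fix $\kappa\in(0,2)$. Constants $C,c>0$, and those implicit in $\OO(\cdot)$ and $\asymp$, depend only on $\kappa$ and $(\mu_p)$ unless we indicate otherwise. We take $N$ large in terms of all fixed parameters. The letter $\alpha$ denotes an element of $\{1,\ii,-\ii\}$, so that $\re(\alpha L_N)$ is one of the three fields in Theorem \ref{thm:main}. We set $\mm=\sqrt{2/\beta}\,\log N$. The open upper half plane is $\HH$. Note that $\log(u/v)=\log u-\log v$ for $u,v\in\HH$.

\subsection{Two standard inequalities}
Let $x$ be a vector of distinct off-diagonal entries from one column of $\sqrt NH$. For a deterministic complex matrix $M$, put $q(M)=x^*Mx-\tr M$.

\begin{lemma}[{\cite[Lemma B.26]{BS}}]\label{lem:quad}
For $p\ge2$ we have $\E|q(M)|^p\le C_p(\tr MM^*)^{p/2}$.
\end{lemma}

Expanding the product, and assuming that $M'$ is symmetric if $\beta=1$, we also have
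\begin{equation}\label{eq:qcov}
\E\, q(M)q(M')=\frac2\beta\tr MM'+\OO\Big(\sum_i|M_{ii}M'_{ii}|\Big).
\end{equation}

\begin{lemma}[{\cite[Theorem 5.8]{BLM}}]\label{lem:conc}
If $Z$ is the largest coordinate of a centered Gaussian vector with variances at most $\sigma^2$, then $\P(|Z-\E Z|\ge x)\le2e^{-x^2/(2\sigma^2)}$ for $x>0$.
\end{lemma}

\subsection{Resolvent identities}
Let $M$ be Hermitian of any size, $z\in\HH$ and $\eta=\im z$. Put $G(z)=(z-M)^{-1}$ and $g(z)=N^{-1}\tr G(z)$. Then $N^{-1}\tr G(z)G(z)^*=|\im g(z)|/\eta$. If $|u-z|\le\eta/2$, then $|u-\lambda|\ge|z-\lambda|/2$ for real $\lambda$, and hence
\begin{equation}\label{eq:ward}
|g'(u)|\le\frac1N\tr G(u)G(u)^*\le\frac{4|g(z)|}{\eta},\qquad
|g''(u)|\le\frac{16|g(z)|}{\eta^2},\qquad |g(u)|\le3|g(z)|.
\end{equation}

A superscript $(i)$ means that row and column $i$ have been deleted. Let $h$ be column $i$ of $M$ without its diagonal entry. The Schur complement
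\begin{equation}\label{eq:schur}
S(z)=z-M_{ii}-h^*G^{(i)}(z)h=\frac1{G_{ii}(z)}=\frac{\det(z-M)}{\det(z-M^{(i)})}
\end{equation}
satisfies $\im S=\eta(1+|G^{(i)}h|^2)\ge\eta\max(1,|S'|)$. It follows that
\begin{equation}\label{eq:logschur}
\tr\log(z-M)-\tr\log(z-M^{(i)})=\log S(z),\qquad |g(z)-g^{(i)}(z)|\le\frac1{N\eta}.
\end{equation}
Indeed, the two sides of the identity are analytic on $\HH$, have the same exponential, and agree asymptotically as $z\to\ii\infty$. Differentiating it gives the inequality.

\subsection{Characteristics}
Define $\theta_0\in(0,\pi/4)$ by $2\cos2\theta_0=2-\kappa$, and let
\[
\cS=\{re^{\ii\theta}:\tfrac12\le r\le2,\ \theta_0\le\theta\le\pi-\theta_0\},\qquad I=[2\theta_0,\pi-2\theta_0].
\]
For $w\in\cS$ and $0\le k\le N$ put
\[
z_k(w)=w+\frac{k}{Nw},\qquad n_k(w)=N|w|^2-k\le4N .
\]
We only consider $w$ with $n_k(w)>0$, and we often omit the argument $w$. For $w,v\in\cS$,
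\begin{equation}\label{eq:geom}
\im z_k=\frac{\im w}{|w|^2}\,\frac{n_k}{N}\asymp\frac{n_k}N,\qquad
\Big|\frac{z_k(w)-z_k(v)}{w-v}\Big|=\Big|1-\frac{k}{Nwv}\Big|\asymp1,
\end{equation}
because $wv$ has argument in $[2\theta_0,2\pi-2\theta_0]$. In particular $|z_k'|\asymp1$.

Let $H_k$ be the upper left $k\times k$ corner of $H$, let $\E_k$ be the expectation given $H_k$, and let $g_k(z)=N^{-1}\tr(z-H_k)^{-1}$. Our two basic quantities are
\[
\Lambda_k(w)=\tr\log(z_k-H_k)-k\log w-\frac{k^2}{2Nw^2},\qquad
\delta_k(w)=g_k(z_k)-\frac{k}{Nw}.
\]
They satisfy
\begin{equation}\label{eq:basic}
\Lambda_0=\delta_0=0,\qquad \Lambda_k'=Nz_k'\,\delta_k,\qquad \Lambda_N(w)=L_N(w+1/w).
\end{equation}
For the last identity, recall that $\int(z-x)^{-1}\rsc(x)dx=1/w$ when $z=w+1/w$ and $|w|>1$. Integrating gives $\int\log(z-x)\rsc(x)dx=\log w+1/(2w^2)$.

\subsection{Adding one row}
For $k<N$ let $h=(H_{i,k+1})_{i\le k}$ and
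\[
R_k=(z_{k+1}-H_k)^{-1},\qquad
Q_k=H_{k+1,k+1}+h^*R_kh-\frac1N\tr R_k,\qquad
d_k=g_k(z_{k+1})-\frac{k+1}{Nw}.
\]
We call $w\in\cS$ \emph{$k$-regular} if $n_k(w)\ge1/c_0$ and $|\delta_k(w)|\le c_0$. Here $c_0>0$ is a constant small enough for the next lemma. Regularity, $R_k$ and $d_k$ are determined by $H_k$.

\begin{lemma}\label{lem:step}
If $w$ is $k$-regular, then $d_k=\delta_k+\OO(1/n_k)$ and $|d_k|\le\frac12\im w$. Moreover $\E_kQ_k=0$, $\E_k|Q_k|^p\le C_pn_k^{-p/2}$ for $p\ge2$, and $\im(w-d_k-Q_k)\ge\im z_{k+1}>0$. Finally,
\begin{equation}\label{eq:step}
\Lambda_{k+1}-\Lambda_k=\log\Big(1-\frac{Q_k+d_k}{w}\Big)+\frac{d_k}w+\OO\Big(\frac{1+|g_k'(z_{k+1})|}{N}+\frac1{n_k^2}\Big),
\end{equation}
and the error term is $\OO(1/n_k)$.
\end{lemma}

\begin{proof}
We have $|g_k(z_k)|\le3$ and $|z_{k+1}-z_k|\le2/N\le\frac12\im z_k$. By \eqref{eq:ward}, $|g_k'|\le CN/n_k$ and $|g_k''|\le CN^2/n_k^2$ on the segment $[z_k,z_{k+1}]$. The first of these bounds gives the claims on $d_k$ and on the size of the error term. Also $\tr R_kR_k^*\le CN^2/n_k$, so Lemma \ref{lem:quad} gives the moments of $Q_k$.

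Since $z_{k+1}-z_k=1/(Nw)$, Taylor's formula at $z_{k+1}$ shows that
\[
\tr\log(z_{k+1}-H_k)-\tr\log(z_k-H_k)=\frac{d_k}{w}+\frac{k+1}{Nw^2}+\OO\Big(\frac{|g_k'(z_{k+1})|}{N}+\frac1{n_k^2}\Big).
\]
For $M=H_{k+1}$ and $i=k+1$, the Schur complement \eqref{eq:schur} at $z_{k+1}$ equals $w-d_k-Q_k$. This gives the bound on its imaginary part and, by \eqref{eq:logschur},
\[
\tr\log(z_{k+1}-H_{k+1})-\tr\log(z_{k+1}-H_k)=\log(w-d_k-Q_k).
\]
To obtain \eqref{eq:step}, add the two displays and subtract $\log w+(2k+1)/(2Nw^2)$.
\end{proof}

\section{Small Scales}\label{sec:local}

This section proves a local law and a bound on the increments of $\Lambda$, in a single induction.

\subsection{The local law}

\begin{proposition}\label{prop:local}
There are constants $K,C\ge1$ with the following property. Let $\e\in(0,1]$ and $D>0$, and set
\[
A=\e\log N,\qquad \cD_k=\{w\in\cS:n_k(w)\ge KA\}.
\]
There is $B=B(\e,D)\ge1$ such that, with probability at least $1-N^{-D}$, for all $0\le l\le k\le N$, $w\in\cD_k$ and $\alpha\in\{1,\pm\ii\}$,
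\begin{align}
|\delta_k|&\le(A/n_k)^{3/5},\label{eq:local}\\
\re\big(\alpha(\Lambda_k-\Lambda_l)\big)&\le CA+B\log(n_l/n_k).\label{eq:incr}
\end{align}
\end{proposition}

It is important that $K$ and $C$ do not depend on $\e$.

\begin{proof}
We choose $K$ at the end, and the constants $C$ below depend on neither $K$ nor $\e$. The sets $\cD_k$ decrease with $k$. In the coordinate $\zeta=\log w$, each of them is a rectangle with sides longer than $1/2$.

\medskip\noindent\emph{First step: an exponential moment.}
If $w$ is $m$-regular, let $x=Q_m/(w-d_m)$ and $\xi_m=\log(1-x)$. Otherwise let $\xi_m=0$. In the regular case $w$, $w-d_m$ and $w-d_m-Q_m$ lie in $\HH$, so the logarithm in \eqref{eq:step} equals $\xi_m+\log(1-d_m/w)$. Therefore
\begin{equation}\label{eq:crude}
\Lambda_{m+1}-\Lambda_m=\xi_m+\OO\big(|\delta_m|^2+1/n_m\big).
\end{equation}
For $p\ge2$ and $x\notin[1,\infty)$ we have
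\begin{equation}\label{eq:elem}
e^{p\re(\alpha\log(1-x))}\le1-p\re(\alpha x)+C_p\big(|x|^2+|x|^p\big).
\end{equation}
For $|x|\le1/2$ this is Taylor's formula. For $|x|>1/2$, the left side is at most $(1+|x|)^p$ if $\alpha=1$ and at most $e^{p\pi}$ if $\alpha=\pm\ii$.

Let $w\in\cD_k$ and $m<k$. Lemma \ref{lem:step} and \eqref{eq:elem} give $\E_me^{p\re(\alpha\xi_m)}\le e^{C_p/n_m}$. Since $\sum_{m=l}^{k-1}1/n_m\le\log(n_l/n_k)$, successive conditioning and Markov's inequality show that
\begin{equation}\label{eq:mart}
\sum_{m=l}^{k-1}\re(\alpha\xi_m)\le A+C_p\log(n_l/n_k)
\end{equation}
with probability at least $1-N^{-p\e}$. Take $p=(D+9)/\e$. By a union bound, with probability at least $1-N^{-D}$ the bound \eqref{eq:mart} holds for all $l,k,\alpha$ and all $w$ in a fixed $N^{-3}$-net of $\cD_k$ with $\OO(N^6)$ points. We work on this event and argue deterministically by induction on $k$. The case $k=0$ is trivial.

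\medskip\noindent\emph{Second step: the increments.}
Assume \eqref{eq:local} at all times $m<k$. If $K^{-3/5}\le c_0$, then every $w\in\cD_k$ is $m$-regular for all $m<k$. Moreover
\[
\sum_{m<k}|\delta_m|^2\le A^{6/5}\sum_{j\ge1}(n_k+j)^{-6/5}\le5A .
\]
Summing \eqref{eq:crude} and using \eqref{eq:mart} gives \eqref{eq:incr} at time $k$ on the net, with $B=C_p+C$. It extends to $\cD_k$, where $|\Lambda_k'|+|\Lambda_l'|\le CN^2$ and $\log(n_l/n_k)$ is $CN$-Lipschitz.

\medskip\noindent\emph{Third step: the derivative.}
We now prove \eqref{eq:local} at time $k$. Fix $w=e^\zeta\in\cD_k$ and put
\[
n=n_k(w),\qquad \tau=(A/n)^{1/3}\le K^{-1/3},\qquad s=\tau n/N,\qquad \sigma=\e/B.
\]
We compare with the earlier time $l=\max(0,k-\lceil N^\sigma n\rceil)$. Either $l=0$ or $n_l(w)\ge N^\sigma n$. In both cases the induction hypothesis gives
\begin{equation}\label{eq:earlier}
|\delta_l(w)|\le N^{-3\sigma/5}(A/n)^{3/5}.
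\end{equation}

Let $f=(\Lambda_k-\Lambda_l)\circ\exp$. For large $K$, the rectangle $\log\cD_k$ contains a horizontal and a vertical segment of length $2s$ starting at $\zeta$. Along them $n_k\ge n/2$, and $z_k$ and $z_l$ each move by at most half of their imaginary part. Thus $n_l/n_k\le5N^\sigma$ on these segments, and there we have
\[
|\im f|\le CA,\qquad |f'''|\le CN(N/n)^2\big(1+|\delta_k(w)|\big).
\]
The first bound is \eqref{eq:incr} with $\alpha=\pm\ii$, since $B\sigma\log N=A$. For the second, $f'''/N$ is by \eqref{eq:basic} a combination with bounded coefficients of $1$, $g_m(z_m)$, $g_m'(z_m)$ and $g_m''(z_m)$ for $m=k,l$. These are bounded by \eqref{eq:ward}, because $|g_m(z_m(w))|\le2+|\delta_m(w)|$.

Any $C^3$ function $u$ on $[0,2s]$ satisfies
\[
2su'(0)=4u(s)-u(2s)-3u(0)+\OO\big(s^3\sup|u'''|\big).
\]
Apply this to $\im f$ on the two segments. Since $|f'|=|\nabla\im f|$ and $A/s=N\tau^2$, we get $|f'(\zeta)|\le CN\tau^2(1+|\delta_k(w)|)$. On the other hand $f'(\zeta)=Nw(z_k'\delta_k-z_l'\delta_l)$, so by \eqref{eq:geom}
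\[
|\delta_k(w)|\le C|\delta_l(w)|+C\tau^2\big(1+|\delta_k(w)|\big).
\]
For large $K$ the term $C\tau^2|\delta_k(w)|$ is absorbed on the left. Then \eqref{eq:earlier} and $\tau^2=(A/n)^{2/3}$ give
\[
|\delta_k(w)|\le C\big(N^{-3\sigma/5}+K^{-1/15}\big)(A/n)^{3/5}.
\]
We fix $K$ so large that $CK^{-1/15}\le1/2$. For large $N$ this proves \eqref{eq:local} at time $k$.
\end{proof}

\subsection{Reaching the real axis}\label{sec:axis}
Let $\cR=\{E+\ii y:|E|\le2-\kappa,\ 0\le y\le1/2\}$ and $r_0=(1+KA/N)^{1/2}$.

\begin{corollary}\label{cor:axis}
On the event of Proposition \ref{prop:local},
\begin{align}
\sup_{|E|\le2-\kappa}\re(\alpha L_N(E))&\le\max_{\theta\in I}\re\big(\alpha\Lambda_N(r_0e^{\ii\theta})\big)+CA,\label{eq:axis}\\
\sup_{z\in\cR}\re(\alpha L_N(z))&\le(B+C)\log N.\label{eq:apriori}
\end{align}
\end{corollary}

\begin{proof}
Every $z\in\cR$ can be written as
\[
z=z_N(re^{\ii\theta})=(r+r^{-1})\cos\theta+\ii(r-r^{-1})\sin\theta,\qquad 1\le r\le2,\quad\theta\in I.
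\]
If $r\ge r_0$, then $re^{\ii\theta}\in\cD_N$, and \eqref{eq:incr} with $l=0$ gives the bound in \eqref{eq:apriori}. If $r<r_0$, let $\hat z\in\cR$ be the point vertically above $z$ on the ellipse $r=r_0$. It has height $\eta\le KA/N$, and $|g_N(\hat z)|\le2$ by \eqref{eq:local}. Both claims follow once we show that
\[
\re(\alpha L_N(z))\le\re(\alpha L_N(\hat z))+CN\eta.
\]

The centering term in $L_N$ is $N$-Lipschitz, so it suffices to consider the sum over eigenvalues. The real part of $\log(z-\lambda_i)-\log(\hat z-\lambda_i)$ is at most $0$. Its imaginary part is $-\im u_i+\OO(|u_i|^2)$, where $u_i=(\hat z-z)/(\hat z-\lambda_i)$. This follows from Taylor's formula if $|u_i|\le1/2$, and from the boundedness of arguments otherwise. Finally, $|\sum u_i|$ and $\sum|u_i|^2$ are both at most $N\eta|g_N(\hat z)|$.
\end{proof}

\begin{remark}\label{rem:four}
The induction uses only $\alpha=\pm\ii$, and for these values the term $|x|^p$ in \eqref{eq:elem} is not needed. So \eqref{eq:local}, and all the bounds of this section on imaginary parts, require only $\mu_4<\infty$.
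\end{remark}

\section{Maximum at Mesoscopic Scales}\label{sec:meso}

In this section we fix $\alpha$, a closed interval $J\subset I$ of positive length, and $b\in\{\frac12,\frac13,\dots\}$. Constants may depend on $J$ and $b$.

\begin{proposition}\label{prop:meso}
Let $k\le N$ and $r\ge1$ be deterministic, with $N^b\le Nr^2-k\le2N^b$. With probability $1-\oo(1)$,
\[
(1-3\sqrt b)\,\mm\le\max_{\theta\in J}\re\big(\alpha\Lambda_k(re^{\ii\theta})\big)\le\mm .
\]
\end{proposition}

Let $\Gamma=\{re^{\ii\theta}:\theta\in J\}$, and let $\cT\subset\Gamma$ be a grid of angular spacing $1/N$, so that $|\cT|\asymp N$. For $m\le k$, the symbol $n_m$ without argument now denotes its value $Nr^2-m\in[N^b,2N]$ on $\Gamma$. Errors will be measured by
\[
e_m=N^{-1}+n_m^{-8/7},\qquad\text{which satisfy}\qquad e_m\le C/n_m,\qquad\sum_{m<k}e_m\le C.
\]

\subsection{The Gaussian field}
For $m<k$ and $w,v\in\cT$ define
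\[
\Sigma_m(w,v)=\frac1\beta\re\frac1{Nw\bar v-m-1}=\frac1\beta\re\sum_{j\ge0}\frac{(m+1)^j}{(Nw\bar v)^{j+1}}.
\]
The series shows that $\Sigma_m$ is positive semidefinite. Let $Y_m\in\mathbb R^{\cT}$ be centered Gaussian vectors with these covariances, independent of each other and of $H$. Set $Y=\sum_{m<k}Y_m$.

\begin{lemma}\label{lem:gauss}
With probability $1-\oo(1)$, we have $(1-2\sqrt b)\,\mm\le\max_{\cT}Y\le(1-b/2)\,\mm$.
\end{lemma}

\begin{proof}
Let $\ell=1/b-1$. Choose times $0=k_0<\dots<k_\ell=k$ with $n_{k_j}\asymp N^{1-jb}$, and let $Z_j=\sqrt\beta\sum_{k_{j-1}\le m<k_j}Y_m$. From $|Nw\bar v-m|^2=n_m^2+Nm|w-v|^2$ we get $|Nw\bar v-m|\asymp n_m+N|w-v|$. Comparing the sum of the $\Sigma_m$ with an integral then gives
\[
\E Z_j(w)Z_j(v)=\log\Big|\frac{Nw\bar v-k_{j-1}}{Nw\bar v-k_j}\Big|+\OO(1)
=\log\frac{N^{-(j-1)b}+|w-v|}{N^{-jb}+|w-v|}+\OO(1).
\]
In particular $\sqrt\beta\,Y(w)$ has variance $(1-b)\log N+\OO(1)$. Since $\sqrt{1-b}<1-b/2$, a union bound proves the upper bound.

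For the lower bound, let $V$ be the number of $w\in\cT$ such that $Z_j(w)\ge\sqrt2\,b\log N$ for all $j\le\ell$. These $\ell$ conditions are independent, and each has probability $N^{-b+\oo(1)}$. If $|w-v|\ge N^{-(j-1)b}$, then $Z_j(w)+Z_j(v)$ has variance $2b\log N+\OO(1)$. In that case condition $j$ holds at both points with probability $\OO(N^{-2b})$.

The proportion of pairs $(w,v)$ for which this separation fails for exactly $i$ values of $j$ is $\OO(N^{-(i-1)b})$. Hence
\[
\E V=|\cT|N^{-\ell b+\oo(1)},\qquad
\E V^2\le|\cT|^2\sum_{i=0}^{\ell}N^{-(i-1)b}N^{-(2\ell-i)b+\oo(1)}=N^{b+\oo(1)}(\E V)^2 .
\]
By Cauchy--Schwarz, $\P(\max Y\ge(1-b)\mm)\ge\P(V\ge1)\ge N^{-b-\oo(1)}$. Lemma \ref{lem:conc} gives
\[
\P\big(|\max Y-\E\max Y|\ge x\,\mm\big)\le2N^{-x^2}.
\]
Together these force $\E\max Y\ge(1-b-\sqrt b-\oo(1))\mm$. Since $b<\sqrt b$, a second use of the last display proves the lower bound.
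\end{proof}

\subsection{Conditional moments of the increments}
For $m<k$ let $\Omega_m$ be the event, determined by $H_m$, that
\begin{align}
|\delta_m(w)|&\le n_m(w)^{-4/7}&&\text{for all $w\in\cS$ with $n_m(w)\ge N^b/2$},\label{eq:good1}\\
|R_m(w)_{ii}|&\le2&&\text{for all $w\in\cT$ and $i\le m$}.\label{eq:good2}
\end{align}

\begin{lemma}\label{lem:good}
With probability at least $1-1/N$, all the $\Omega_m$ occur and \eqref{eq:good1} also holds for $m=k$.
\end{lemma}

\begin{proof}
Since $4/7<3/5$, Proposition \ref{prop:local} with $\e=1$ and $D=2$ gives \eqref{eq:good1} for all $m\le k$. For \eqref{eq:good2}, apply \eqref{eq:schur} to $H_m$ at $z=z_{m+1}(w)$:
\[
1/R_m(w)_{ii}=z-g^{(i)}(z)-Q^{(i)},\qquad Q^{(i)}=H_{ii}+h^*G^{(i)}(z)h-g^{(i)}(z).
\]
Under \eqref{eq:good1}, Lemma \ref{lem:step} and \eqref{eq:logschur} give $g^{(i)}(z)=(m+1)/(Nw)+\oo(1)$. Thus $|g^{(i)}(z)|\le2$ and $z-g^{(i)}(z)=w+\oo(1)$. As $|w|\ge1$, it suffices to have $|Q^{(i)}|\le1/4$. Conditioning on $H_m^{(i)}$ and using Lemma \ref{lem:quad} and \eqref{eq:ward}, we find
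\[
\P\big(|g^{(i)}(z)|\le2,\ |Q^{(i)}|>1/4\big)\le C_pN^{-bp/2}.
\]
We take $p$ large and sum over the $\OO(N^3)$ triples $(m,i,w)$.
\end{proof}

Define $X_m\in\mathbb R^{\cT}$ by $X_m(w)=\one_{\Omega_m}\re\big(\alpha(\Lambda_{m+1}(w)-\Lambda_m(w))\big)$.

\begin{lemma}\label{lem:moments}
On $\Omega_m$, uniformly in $w,v\in\cT$,
\begin{gather*}
\E_mX_m(w)=\OO(e_m),\qquad \E_mX_m(w)X_m(v)=\Sigma_m(w,v)+\OO(e_m),\\
\E_m\|X_m\|_\infty^3+\E\|Y_m\|_\infty^3=\OO(e_m).
\end{gather*}
\end{lemma}

\begin{proof}
\emph{First step: the covariance of $Q_m$.}
For small $c$, a disc of radius $cn_m/N$ centered on $\Gamma$ lies in $\cS$, and $n_m(\cdot)\ge n_m/2$ on it. By \eqref{eq:good1} and Lemma \ref{lem:step}, its points are $m$-regular and satisfy $|d_m|\le Cn_m^{-4/7}$. Cauchy's estimate gives $|d_m'|\le CNn_m^{-11/7}$ on $\Gamma$.

Let $w,v\in\Gamma$, $t=(m+1)/N$, $z=z_{m+1}(w)$ and $u=z_{m+1}(v)$, so that $g_m(z)=t/w+d_m(w)$. By \eqref{eq:geom}, $|z-u|\ge c|w-v|$ and $|z-\bar u|\ge cn_m/N$. The resolvent identity therefore gives
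\begin{align*}
\frac1{N^2}\tr R_m(w)R_m(v)&=-\frac{g_m(z)-g_m(u)}{N(z-u)}=\OO(e_m),\\
\frac1{N^2}\tr R_m(w)R_m(v)^*&=-\frac{g_m(z)-\overline{g_m(u)}}{N(z-\bar u)}=\frac{t}{N(w\bar v-t)}+\OO(e_m).
\end{align*}
Letting $v\to w$ in the first line shows that $|g_m'(z)|/N=\OO(e_m)$. So the error term in \eqref{eq:step} is $\OO(e_m)$.

Now take $w,v\in\cT$ and apply \eqref{eq:qcov}. By \eqref{eq:good2} the diagonal terms contribute $\OO(1/N)$, and so does $H_{m+1,m+1}$. Using $\frac{t}{w\bar v(w\bar v-t)}=\frac1{w\bar v-t}-\frac1{w\bar v}$, we obtain
\begin{equation}\label{eq:Qcov}
\E_mQ_m(w)Q_m(v)=\OO(e_m),\qquad
\E_m\frac{Q_m(w)\overline{Q_m(v)}}{w\bar v}=\frac{2/\beta}{Nw\bar v-m-1}+\OO(e_m).
\end{equation}

\noindent\emph{Second step: expanding the logarithm.}
Let $x=(Q_m+d_m)/w$. By Lemma \ref{lem:step}, $\E_m|x|^p\le C_pn_m^{-p/2}$ and $|1-x|\ge\frac12\im z_{m+1}\ge1/N$. The last bound implies $|\log(1-x)+x+x^2/2|\le C|x|^3\log N$, as one sees by treating $|x|\le1/2$ and $|x|>1/2$ separately. Thus \eqref{eq:step} becomes
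\[
\Lambda_{m+1}-\Lambda_m=-\frac{Q_m}w-\frac{x^2}2+\OO\big(|x|^3\log N+e_m\big).
\]
We have $\E_mx^2=(\E_mQ_m^2+d_m^2)/w^2=\OO(e_m)$. Also $n_m^{-3/2}\log N\le e_m$, because $n_m\ge N^b$. This proves the first claim.

The same expansion shows that $X_m+\re(\alpha Q_m/w)$ has conditional $L^p$ norm at most $C_p/n_m$. So we may replace $X_m$ by $-\re(\alpha Q_m/w)$ in the second claim, at cost $\OO(n_m^{-3/2})$. That claim then follows from \eqref{eq:Qcov} and $2\re a_1\re a_2=\re(a_1a_2+a_1\bar a_2)$.

Finally, each coordinate of $X_m$ or $Y_m$ has conditional $L^p$ norm at most $C_pn_m^{-1/2}$. The two third moments are therefore at most $C_p|\cT|^{3/p}n_m^{-3/2}$. For $p=9/b$ this is $\OO(n_m^{-7/6})=\OO(e_m)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:meso}}
Let $\nu=(\log N)^{1/4}$ and, for $y\in\mathbb R^{\cT}$,
\[
F(y)=\frac1\nu\log\sum_{w\in\cT}e^{\nu y_w}=\max_{\cT}y+\OO\big((\log N)^{3/4}\big).
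\]
The numbers $\pi_w=\partial_wF$ form a probability vector, and $\partial_v\pi_w=\nu\pi_w(\one_{v=w}-\pi_v)$. So the absolute values of the partial derivatives of $F$ of order $1,2,3$ sum to at most $1,2\nu,6\nu^2$ respectively.

Choose a smooth $\phi:\mathbb R\to[0,1]$, compactly supported in $(1-3\sqrt b,1)$ and equal to $1$ near $[1-2\sqrt b,1-b/2]$. Let $\Phi=\phi(F/\mm)$. For $\Phi$, each of the three sums of derivatives is $\OO((\log N)^{-1/2})$.

Put $X=\sum_{m<k}X_m$ and $W_m=\sum_{l<m}X_l+\sum_{m<l<k}Y_l$. Then
\[
\Phi(X)-\Phi(Y)=\sum_{m<k}\big(\Phi(W_m+X_m)-\Phi(W_m+Y_m)\big).
\]
Expand both terms to second order at $W_m$. Then condition on $H_m$ and $(Y_l)_{l>m}$, which determine $W_m$. On $\Omega_m$, Lemma \ref{lem:moments} bounds the differences of the linear and quadratic terms, and both remainders. Off $\Omega_m$ we have $X_m=0$ and $|\Sigma_m|\le1$, and this has probability at most $1/N\le e_m$. Hence
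\[
|\E\Phi(X)-\E\Phi(Y)|\le\frac{C}{\sqrt{\log N}}\sum_{m<k}e_m=\oo(1).
\]
By Lemma \ref{lem:gauss}, $\E\Phi(Y)\to1$. So $F(X)/\mm$ lies in the support of $\phi$ with probability $1-\oo(1)$.

On the event of Lemma \ref{lem:good} we have $X=\re(\alpha\Lambda_k)$ on $\cT$, and $|\Lambda_k'|\le CN$ on $\Gamma$ by \eqref{eq:basic}. Thus $\max_\Gamma\re(\alpha\Lambda_k)=F(X)+\oo(\log N)$, which completes the proof.\qed

\section{Maximum for Wigner Matrices}\label{sec:final}

Fix $\alpha\in\{1,\pm\ii\}$ and let $M_N=\sup_{|E|<2-\kappa}\re(\alpha L_N(E))$. Theorem \ref{thm:main} states that $M_N/\mm\to1$ in probability.

\subsection{Upper bound in Theorem \ref{thm:main}}
Let $\e\in(0,1]$ and apply Proposition \ref{prop:local} with $D=1$. Choose $b\in\{\frac12,\frac13,\dots\}$ with $b\le\e/B$, and let $k=N-\lceil N^b\rceil$. On the circle $|w|=r_0$ we have $n_N=KA$ and $N^b\le n_k\le2N^b$, so $B\log(n_k/n_N)\le A$. By \eqref{eq:axis}, \eqref{eq:incr} and Proposition \ref{prop:meso} with $J=I$, with probability $1-\oo(1)$,
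\[
M_N\le\max_{\theta\in I}\re\big(\alpha\Lambda_k(r_0e^{\ii\theta})\big)+CA\le\mm+C\e\log N .
\]
Since $C$ does not depend on $\e$, this proves the upper bound.

\subsection{Lower bound in Theorem \ref{thm:main}}\label{sec:lower}
Apply Proposition \ref{prop:meso} with $b<1/9$, $k=N$, $r^2=1+N^{b-1}$ and $J=\{\theta\in I:4|\cos\theta|\le2-\kappa\}$. With probability $1-\oo(1)$ there is a point $z_*=E_*+\ii\eta_*$ such that
\[
|E_*|\le\tfrac34(2-\kappa),\qquad0<\eta_*\le N^{b-1},\qquad\re(\alpha L_N(z_*))\ge(1-3\sqrt b)\,\mm .
\]
We may also assume that \eqref{eq:apriori} holds with $\e=D=1$.

The harmonic function $\psi(E+\ii y)=(E-E_*)^2+y-y^2$ is nonnegative on $\cR$. It is at least $c$ on the top and on the two vertical sides. By \eqref{eq:apriori}, for a large constant $C_1$ the function
\[
U=\re(\alpha L_N)-C_1\psi\log N
\]
is at most $0$ on these three sides, and at most $M_N$ on the rest of the boundary. It is harmonic and bounded above inside $\cR$, and continuous up to the boundary except at the eigenvalues. The maximum principle for functions bounded above allows finitely many exceptional boundary points. Since $\psi(z_*)\le\eta_*$, it gives
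\[
\max(M_N,0)\ge U(z_*)\ge(1-3\sqrt b)\,\mm-C_1N^{b-1}\log N .
\]
The right side is positive for large $N$, so it is a lower bound for $M_N$. As $b$ can be arbitrarily small, Theorem \ref{thm:main} is proved.\qed

\subsection{Proof of Corollary \ref{cor:rig}}
Let $F_{\rm sc}$ be the distribution function of $\rsc$ and $\mathcal N(E)=\#\{i:\lambda_i\le E\}$. Then
\[
\im L_N(E)=\pi\big(NF_{\rm sc}(E)-\mathcal N(E)\big).
\]
Choose $\kappa'>0$ such that $|\gamma_i|\le2-2\kappa'$ whenever $\kappa N\le i\le(1-\kappa)N$. Apply \eqref{eq:apriori} with $\kappa'$ in place of $\kappa$, $\e=1$ and $\alpha=\pm\ii$. With probability at least $1-N^{-D}$, we get $|NF_{\rm sc}-\mathcal N|\le C_D\log N$ on $[-2+\kappa',2-\kappa']$. The density $\rsc$ is bounded below there. Hence $\mathcal N(\gamma_i-s)<i\le\mathcal N(\gamma_i+s)$ for $s=C_D'(\log N)/N$, which proves (ii).

On the same event, Taylor's formula gives $N\rsc(\gamma_i)(\lambda_i-\gamma_i)=NF_{\rm sc}(\lambda_i)-i+\OO(1)$. Moreover, for small $c>0$,
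\[
\sup_{|E|<c}\im L_N(E)-\pi\le\max_i\pi\big(NF_{\rm sc}(\lambda_i)-i\big)\le\sup_{|E|<2-\kappa'}\im L_N(E).
\]
For the first inequality take $i=\mathcal N(E)+1$, which lies in $[\kappa N,(1-\kappa)N]$ and satisfies $\lambda_i>E$. For the second let $E\uparrow\lambda_i$, so that $\mathcal N(E)<i$. Theorem \ref{thm:main}, applied to both ends, proves (i).\qed

\end{document}
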